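\documentclass[fleqn,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent\textbf{Proof.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathfrak F}

\begin{document}

\title{Coalescence of invasions and connectivity of the\\ minimal spanning forest in an ultrametric space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study invasion percolation and the minimal spanning forest for long-range percolation on the hierarchical group of order $N$, where points at distance $k$ are connected with probability of order $N^{-(1+\delta)k}$. For every $N\ge2$ we show that the forest is a single tree if $\delta\ge1/3$, and that it has infinitely many trees if $0<\delta<1/3$. Thus the transition occurs at the upper critical dimension of percolation, as Jackson and Read predicted for Euclidean lattices, and not at the analogue $\delta=1/4$ of the dimension proposed by Newman and Stein. At the critical dimension itself the forest is connected. The proofs rest on near-critical estimates for the labels used by an invasion. They also give infinitely many trees for long-range percolation on $\Z^d$ with decay exponent $d+\alpha$, $\alpha<\min(1,d/3)$.
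\end{abstract}

\tableofcontents

\section{Introduction}

Optimization on networks with random costs is a meeting point of network science and the physics of disorder. When the edges of an infinite graph carry independent labels, the rule that defines the minimal spanning tree of a finite graph produces a spanning forest. Its trees are traced by \emph{invasion percolation}, the process that starts at a vertex and always crosses the cheapest edge leaving the set it has visited. Newman and Stein \cite{NS} showed that the ground states of a strongly disordered spin glass are obtained by choosing one sign for each tree. So there are two ground states if the forest is connected, and uncountably many if it has infinitely many trees.

The number of trees is a long-standing problem (see \cite{LPS}). The forest is connected on $\Z^2$ \cite{CCN} and on slabs \cite{NTW}, and it is expected to become disconnected in high dimensions. Newman and Stein \cite{NS} placed the transition at $d=8$, where two four-dimensional sets cease to meet. Jackson and Read \cite{JR} argued for $d=6$, the upper critical dimension of percolation. For the uniform spanning forest the corresponding question was answered by Pemantle \cite{P} through intersections of random walks. An invasion remembers its whole past, and no such tool is available for it.

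Since the work of Dyson \cite{Dy}, hierarchical lattices have been used to examine how a model depends on dimension. Percolation on the hierarchical group $\Omega_N$, with connection probabilities $c_k/N^{(1+\delta)k}$ at distance $k$, was studied by Dawson and Gorostiza \cite{DG1} and by Koval, Meester and Trapman \cite{KMT}. For constant $c_k$ there is a phase transition precisely when $0<\delta<1$. In \cite{DG2}, Dawson and Gorostiza proved that the random walk on the infinite cluster is transient for $\delta<1$, and found a transition between recurrence and transience at $\delta=1$. Hutchcroft \cite{H2,H3} determined the two-point function and the cluster volumes at the critical point, and showed that $\delta=1/3$ plays the role of dimension six.

The present paper concerns the dichotomy for invasions that corresponds to recurrence and transience for walks: do two invasions eventually meet? We prove that for $\delta\ge1/3$ they always do, so that the forest is one tree (Theorem \ref{T.one}), and that for $\delta<1/3$ there are infinitely many trees (Theorem \ref{T.many}). This holds for every $N\ge2$. To our knowledge it is the first determination of the critical dimension for the connectivity of a minimal spanning forest.

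The Euclidean counterpart is long-range percolation on $\Z^d$ with rates $\|x-y\|^{-d-\alpha}$, for which we put $\delta=\alpha/d$. Theorem \ref{T.many} also covers this model when $\alpha<\min(1,d/3)$. We do not prove connectivity in the Euclidean case, and our arguments do not apply to the nearest neighbour lattice.

The value $1/3$ can be understood as follows. In the mean-field range a large critical cluster in a ball of $N^k$ points has about $N^{2\delta k}$ points, so two independent ones meet when $\delta>1/4$. This is the count of Newman and Stein. However, an invasion can enter the territory of another one only through an edge whose label exceeds the critical value by at most about $N^{-\delta k}$. The chance of meeting at scale $k$ is therefore about $N^{(3\delta-1)k}$. At $\delta=1/3$ a logarithmic correction makes it of order $1/k$, which is not summable. To turn this into a proof one has to bound the labels used by an invasion, and this is a question about slightly supercritical percolation. The results of \cite{H2,H3} concern the critical point, and the passage from them to such bounds is the main part of our work.

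We now define the model. For an integer $N\ge2$, $\Omega_N$ is the group of sequences $x=(x_1,x_2,\dots)$ in $\Z/N\Z$ with finitely many non-zero terms. Its ultrametric is $\rho(x,y)=\max\{i:x_i\neq y_i\}$, with $\rho(x,x)=0$. A \emph{$k$-ball} is a ball of radius $k$. It has $N^k$ points, and $B_k$ is the one containing $0$. Fix $\delta>0$ and let
\[
t_k=N^{-(1+\delta)k}.
\]
To each $k\ge1$ and each ordered pair $(u,v)$ with $\rho(u,v)\le k$ we attach an independent Poisson process of rate $t_k/2$ on $(0,\infty)$. Each of its points is the \emph{label} of an unoriented edge between $u$ and $v$, said to be of \emph{layer} $k$. The smallest label between distinct points $u,v$ is exponential with rate
\[
J(u,v)=\sum_{k\ge\rho(u,v)}t_k=\frac{N^{-(1+\delta)\rho(u,v)}}{1-N^{-1-\delta}} .
\]
Loops and the larger labels do not affect the objects defined below. They are kept because the independence of the layers is convenient. On $\Z^d$ each pair carries one Poisson process, of rate $J(u,v)=\|u-v\|^{-d-\alpha}$, and we always assume $0<\alpha<\min(1,d/3)$. We write $|J|=\sum_{v\ne0}J(0,v)$.

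An edge is \emph{$\beta$-open} if its label is at most $\beta$. The $\beta$-open edges form the usual long-range percolation. We denote by $\cC$ the cluster of $0$, by $\theta(\beta)$ the probability that it is infinite, and by $\beta_c$ the critical point. The subscript in $P_\beta$ and $E_\beta$ indicates which edges are open.

An edge belongs to the (wired) \emph{minimal spanning forest} $\cF$ if, in the graph of all edges with smaller labels, its ends lie in different clusters and at least one of these is finite. The \emph{invasion} from $x$ is defined by $I_1=\{x\}$ and by the rule that $I_{n+1}$ is $I_n$ together with the outer end of the edge of smallest label leaving $I_n$. This label is denoted by $\ell_n$, and $I(x)=\bigcup_nI_n$. The \emph{$k$-invasion} is defined in the same way using only layers $1,\dots,k$, so it stays in a $k$-ball. Constants $c,C$ are positive and depend only on the parameters of the model, unless another dependence is indicated.

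Section 2 contains the estimates on near-critical percolation. In Section 3 we use them to bound the labels of an invasion. The results on the forest are proved in Section 4.

\section{Percolation near the critical point}

\subsection{Known results}

On $\Omega_N$ we have $\beta_c=\infty$ if $\delta\ge1$. If $0<\delta<1$, then $0<\beta_c<\infty$, $\theta$ is continuous, and $\theta(\beta_c)=0$ \cite{KMT}.

Let $\tau(x)=P_{\beta_c}(x\in\cC)$. Then $\tau(x)\le CN^{-(1-\delta)\rho(0,x)}$ on $\Omega_N$ \cite{H2}, and $\tau(x)\le C(1+\|x\|)^{-d+\alpha}$ on $\Z^d$ \cite{H5}. In both cases $\tau\in\ell^p$ for all $p>1/(1-\delta)$. If $\delta<1/3$, Young's inequality gives
\begin{equation}\label{tri}
\tau*\tau*\tau\in\ell^q\quad\text{for some }q\in(1,\infty).
\end{equation}
In particular the triangle condition holds, and therefore \cite{BA,H4}
\begin{equation}\label{mf}
P_{\beta_c}(|\cC|\ge n)\asymp n^{-1/2},\qquad \theta(\beta)\asymp\beta-\beta_c\quad\text{as }\beta\downarrow\beta_c .
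\end{equation}

A \emph{$k$-cluster} is a cluster formed by the open edges of layers at most $k$, and $K_k$ is the $k$-cluster of $0$. Put
\[
s_k=N^{(1+\delta)k/2}\ \text{ if }1/3<\delta<1,\qquad s_k=k^{-1/2}N^{2k/3}\ \text{ if }\delta=1/3 .
\]
By \cite[Section 1.2]{H3}, with $d=1$, $L=N$ and $\alpha=\delta$ there, $E_{\beta_c}|K_k|^p\asymp N^{\delta k}s_k^{p-1}$ for each integer $p\ge1$. The Paley--Zygmund inequality for the size-biased law gives $E_{\beta_c}[|K_k|;|K_k|\ge cs_k]\ge cN^{\delta k}$. By the Cauchy--Schwarz inequality it follows that
\begin{equation}\label{large}
P_{\beta_c}(|K_k|\ge cs_k)\ge cN^{\delta k}/s_k\qquad(1/3\le\delta<1).
\end{equation}

Finally, consider any independent bond percolation on a finite set. Let $Q_p$ be the sum of the $p$th powers of the cluster sizes. Let $M$ be the least integer such that a cluster of size at least $M$ exists with probability at most $1/e$. The universal tightness theorem \cite[Section 2]{H1} states that the cluster $K$ of any given vertex satisfies $P(|K|\ge\lambda M)\le Ce^{-\lambda/C}P(|K|\ge M)$ for $\lambda\ge1$, with an absolute constant $C$. Hence
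\begin{equation}\label{tight}
EQ_3\le CM\,EQ_2,\qquad EQ_4\le CM^2EQ_2 .
\end{equation}

\subsection{Short and long edges}

Split the edges, in a translation-invariant way, into two independent families called \emph{short} and \emph{long}. Let $K$ be the cluster of $0$ formed by the open short edges, and suppose that the long edges at a vertex have total rate at most $\Gamma$. The next inequality is of the type introduced in \cite{AB}.

\begin{lemma}\label{L.ghost}
Let $\mu=E_\beta[1-e^{-h|\cC|}]$ if $h>0$, and $\mu=\theta(\beta)$ if $h=0$. Then
\[
\mu\le E_\beta\big[1-e^{-(h+\beta\Gamma\mu)|K|}\big].
\]
\end{lemma}

\begin{proof}
Colour the vertices green independently with probability $1-e^{-h}$. Call a vertex successful if its cluster is infinite or contains a green vertex. This has probability $\mu$. Condition on $K=S$, with $S$ finite. If $0$ is successful, then either $S$ has a green vertex, or an open long edge joins $S$ to a vertex that is successful in the complement of $S$. Given the configuration in this complement, the number of such edges is Poisson, with a random parameter whose mean is at most $\beta\Gamma\mu|S|$. Apply Jensen's inequality.
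\end{proof}

At \emph{scale $i$} the short edges are those of layers at most $i$ on $\Omega_N$, and those of length at most $2^i$ on $\Z^d$. In both cases the short cluster of $0$ is denoted by $K_i$. We set
\[
\Gamma_i=\sum_{j>i}N^jt_j\asymp N^{-\delta i}\ \text{ on }\Omega_N,\qquad
\Gamma_i=\sum_{\|v\|>2^i}J(0,v)\asymp2^{-\alpha i}\ \text{ on }\Z^d .
\]
The rate of long edges between two given vertices is at most $C\Gamma_i^{1+1/\delta}$. For $\delta<1/3$ we define $s_i=\Gamma_i^{-2}$, and in all cases we put
\[
\theta_i=\frac1{\Gamma_is_i}.
\]
The quantity $s_i$ is the size of a large critical cluster at scale $i$. We will see that $\theta_i$ is the density of the infinite cluster at which scale $i$ becomes supercritical.

\begin{lemma}\label{L.gain}
Let $\delta\le1/3$. There is $c_0>0$ such that, if $i$ is large and $\theta(\beta)\ge2\theta_i/\beta_c$, then
\[
\beta\Gamma_is_i\,E_\beta\big[1-e^{-|K_i|/s_i}\big]\ge1+c_0 .
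\]
\end{lemma}

\begin{proof}
Drop the index $i$ and let $Z=1-e^{-|K|/s}$. The function $\phi(h)=E_\beta[1-e^{-h|K|}]/h$ is decreasing. Lemma \ref{L.ghost} gives $\beta\Gamma\phi(\beta\Gamma\theta(\beta))\ge1$, and by hypothesis $\beta\Gamma\theta(\beta)\ge2/s$. Therefore
\[
\beta\Gamma\phi(1/s)=\beta\Gamma\phi(2/s)+\tfrac12\beta\Gamma s\,E_\beta Z^2\ge1+\tfrac12\beta_c\Gamma s\,E_{\beta_c}Z^2 .
\]
It remains to show that $\Gamma s\,E_{\beta_c}Z^2\ge c$. For $\delta=1/3$ this follows from (\ref{large}).

For $\delta<1/3$, (\ref{mf}) gives $\mu:=E_{\beta_c}[1-e^{-|\cC|/s}]\asymp s^{-1/2}=\Gamma$. Thus $1/s+\beta_c\Gamma\mu\le C/s$, and Lemma \ref{L.ghost} yields $E_{\beta_c}Z\ge c\Gamma$. Also by (\ref{mf}),
\[
E_{\beta_c}[Z;Z\le\eta]\le E_{\beta_c}\min(|\cC|/s,\eta)\le C\sqrt\eta\,\Gamma .
\]
Choosing $\eta$ small we get $E_{\beta_c}Z^2\ge c\Gamma=c/(\Gamma s)$.
\end{proof}

\subsection{Large clusters for $\delta>1/3$}

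Below the upper critical dimension we need the following near-critical form of hyperscaling.

\begin{lemma}\label{L.big}
Let $1/3<\delta<1$. There is $C_1$ such that, if $L\ge2$, $\beta\le\beta_c+1$ and $\theta(\beta)\ge L^{C_1}\theta_i$, then $B_i$ contains a $\beta$-open $i$-cluster of size at least $Ls_i$ with probability at least $1-e^{-L}$.
\end{lemma}

\begin{proof}
Note that $\beta>\beta_c$ and that $t_k=s_k^{-2}$.

\emph{Step 1. A large cluster reproduces itself.} This is a renormalization argument of the kind used in \cite{DG1,KMT}. Choose $w$ so large that $\nu=N^w$ satisfies $\nu^{(1-\delta)/2}\ge12$ and
\[
P(\mathrm{Bin}(\nu,1-p)<\nu/6)\le p^2/2\quad\text{for all }p\le2/3 .
\]
This is possible by the bound $2^\nu p^{5\nu/6}$ for $p\le1/8$, and by the law of large numbers for the remaining $p$.

Suppose that $B_l$ contains an $l$-cluster of size at least $\lambda's_l$, except with probability $p\le2/3$. Then, except with probability $p^2/2$, at least $\nu/6$ of the $l$-balls in $B_{l+w}$ contain such a cluster. These clusters are pairwise joined by open edges of layer $l+w$, except with probability $\nu^2\exp(-\beta_c\lambda'^2\nu^{-2})$. Their union has at least $\lambda's_l\nu/6\ge2\lambda's_{l+w}$ vertices. By induction there is a constant $\lambda\ge1$ with the following property. If $B_l$ has an $l$-cluster of size at least $\lambda s_l$ with probability at least $1/3$, then for all $r\ge0$
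\begin{equation}\label{amp}
P\big(B_{l+rw}\text{ has no $(l+rw)$-cluster of size}\ge2^r\lambda s_{l+rw}\big)\le(2/3)^{2^r}.
\end{equation}

\emph{Step 2. A first large cluster.} Let $M_l$ be the number $M$ of (\ref{tight}) for the $l$-clusters in $B_l$. We claim that there are constants $R,\Theta$ such that
\begin{equation}\label{first}
\theta(\beta)\ge\Theta\theta_j\quad\Longrightarrow\quad M_l>2\lambda s_l\ \text{ for some }l\in[j,j+R+1].
\end{equation}
Suppose that $\theta(\beta)\ge\Theta\theta_j$ but $M_l\le2\lambda s_l$ throughout this range. We pass from the $l$-clusters in $B_{l+1}$ to the $(l+1)$-clusters by increasing the intensity $t$ of the open edges of layer $l+1$ from $0$ to $\beta t_{l+1}$. Two clusters of sizes $x,y$ merge at rate $xy$.

We first bound $\sigma(t)=EQ_2$, following an argument of Hutchcroft \cite{H3}. By Jensen's inequality and (\ref{tight}),
\[
\sigma'=E[Q_2^2-Q_4]\ge\sigma^2-CM_{l+1}^2\sigma .
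\]
If $\sigma(0)\ge2CM_{l+1}^2$, then $\sigma'\ge\sigma^2/2$ for all $t$, and this forces $\sigma(0)\le2/(\beta t_{l+1})$. In either case $\sigma(0)\le Cs_l^2$. That is,
\begin{equation}\label{chi}
E_\beta|K_l|\le CN^{\delta l},\qquad j\le l\le j+R,
\end{equation}
with $C$ independent of $R$.

Now run the interpolation through the layers $j+1,\dots,j+R$, and let $K$ be the current cluster of $0$. While layer $l+1$ is being added, put $g=\beta\Gamma_l-N^{l+1}t$. This bounds the intensity at one vertex of the open edges not yet added, and it decreases continuously from $\beta\Gamma_j$ to $\beta\Gamma_{j+R}$. Let
\[
a=\frac1{\beta\Gamma_{j+R}\theta(\beta)}\le\frac{C_R\,s_j}{\Theta}.
\]
Lemma \ref{L.ghost} gives $\theta(\beta)\le E\min(1,g\theta(\beta)|K|)$, so at all times
\begin{equation}\label{dust}
E\min(|K|,a)\ge1/g .
\end{equation}

Set $U(x)=(x-a)_+^2$ and $D(x)=x\min(x,a)$. Then
\begin{equation}\label{elem}
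xy\,[U(x+y)-U(x)-U(y)]\ge2U(x)D(y)+2U(y)D(x).
\end{equation}
Indeed, if $x,y\le a$ the right side vanishes. If $y\le a<x$, the bracket is at least $2(x-a)y$. If $x=a+p$ and $y=a+p'$ with $p,p'>0$, the bracket is at least $2a(p+p')$, while the right side divided by $xy$ equals $2a(p^2/x+p'^2/y)$.

Let $\mathbf U$ and $\mathbf D$ be the sums of $U$ and $D$ over the clusters in $B_{l+1}$. Both increase when clusters merge. By (\ref{elem}), the bound $U(x)D(x)\le ax^3$ and the Harris inequality,
\[
\frac d{dt}E\mathbf U\ge2E[\mathbf U\mathbf D]-2aEQ_3\ge2E\mathbf U\,E\mathbf D-2aEQ_3 .
\]
We have $E\mathbf D=N^{l+1}E\min(|K|,a)$ and $E\mathbf U=N^{l+1}u$, where $u=E[U(|K|)/|K|]$. The function $u$ is continuous across the layers. Using (\ref{dust}) we obtain
\[
-\frac d{dg}(g^2u)\ge-2ag^2N^{-2(l+1)}EQ_3 .
\]
By (\ref{tight}) and (\ref{chi}), $EQ_3\le C_Rs_j^3$. Since $g\le CN^{-\delta j}$ and $s_j^4=N^{2(1+\delta)j}$, it follows that $g^2u$ decreases during the whole interpolation by at most $C_R(a/s_j)N^{-\delta j}$.

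If $a/s_j$ is small, then (\ref{large}) shows that initially $u\ge cN^{\delta j}$, so $g^2u\ge cN^{-\delta j}$ with $c$ independent of $R$. At the end, $g^2u\le CN^{-\delta(j+R)}$ by (\ref{chi}). Choosing first $R$ and then $\Theta$ large, we reach a contradiction. This proves (\ref{first}).

\emph{Step 3. Conclusion.} Let $r_0=\lceil C_2\log L\rceil$ and $j=i-R-1-wr_0$, where $C_2$ is a large constant. Recall that $\theta_i\asymp N^{-(1-\delta)i/2}$. If $C_1$ is large enough, the hypothesis and the bound $\theta(\beta)\le1$ imply $j\ge1$ and $\theta(\beta)\ge\Theta\theta_j$. Take $l$ as in (\ref{first}). By the definition of $M_l$, a cluster of size at least $M_l-1\ge\lambda s_l$ is present in $B_l$ with probability greater than $1/e$. Apply (\ref{amp}) with $r=\lfloor(i-l)/w\rfloor\ge r_0$. For large $C_2$ we have $2^r\lambda s_{l+rw}\ge Ls_i$ and $(2/3)^{2^r}\le e^{-L}$.
\end{proof}

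\section{The labels used by an invasion}

If $\ell_n>\beta$, then $I_n$ is a union of $\beta$-open clusters. In this section we show that this is unlikely when $n$ is large in terms of $\beta-\beta_c$.

\subsection{An exploration with positive drift}

\begin{lemma}\label{L.drift}
Let $\delta\le1/3$. There are $c>0$ and $m_0$ with the following property. If $i$ is large, $\beta\le\beta_c+1$, $\theta(\beta)\ge2\theta_i/\beta_c$ and $A>0$, then
\[
P\big(\ell_n>\beta\text{ for some }n\in[As_i,\,c\,\Gamma_i^{1-1/\delta}]\big)\le e^{-cA}.
\]
This holds for the invasion, and on $\Omega_N$ also for the $k$-invasion with $k\ge i+m_0$.
\end{lemma}

\begin{proof}
Let $V$ be the whole lattice, or the $k$-ball in the case of the $k$-invasion. Let $J'(v,z)$ be the rate of the available long edges at scale $i$. On $\Omega_N$ this is the sum of $t_j$ over the available layers $j>i$ with $j\ge\rho(v,z)$, and we use the same formula for $z=v$. Then $\Gamma=\sum_zJ'(v,z)$ equals $\Gamma_i$ or $\Gamma_i-\Gamma_k$. Put $h=1/s_i$ and $c_1=c_0/2$. If $m_0$ is large, Lemma \ref{L.gain} and continuity give $\beta'\le\beta$ such that
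\begin{equation}\label{mu}
\mu:=E_{\beta'}[1-e^{-h|K_i|}]\quad\text{satisfies}\quad\beta\Gamma\mu=(1+c_1)h .
\end{equation}

We first estimate the effect of deleting a finite set $S\subset V$. For $z\notin S$, let $K^z$ be the cluster of $z$ formed by the $\beta'$-open short edges in $V\setminus S$, and let $\mu^S(z)=E[1-e^{-h|K^z|}]$. For $z\in S$ put $\mu^S(z)=0$. Use green vertices as in Lemma \ref{L.ghost}. If $z\notin S$ is joined to a green vertex by short edges, but not within $V\setminus S$, then $K^z$ has no green vertex, and an open edge leads from $K^z$ to a vertex of $S$ that reaches a green vertex off $K^z$. Hence
\[
0\le\mu-\mu^S(z)\le\beta\mu\,E\big[e^{-h|K^z|}J(K^z,S)\big],
\]
where $J(A,B)=\sum_{u\in A,v\in B}J(u,v)$. Sum over $z$ and use $xe^{-hx}\le(1-e^{-hx})/h$:
\[
\begin{aligned}
\sum_{z\in V}(\mu-\mu^S(z))&\le\mu|S|+\beta\mu\sum_{u\notin S}J(u,S)\,E\big[|K^u|e^{-h|K^u|}\big]\\
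&\le\mu|S|\,(1+\beta|J|\mu/h)\le C\mu|S|/\Gamma .
\end{aligned}
\]
Since $J'\le C\Gamma^{1+1/\delta}$, we conclude that for every $v\in V$
\begin{equation}\label{depl}
\sum_zJ'(v,z)\mu^S(z)\ge\Gamma\mu\,\big(1-C|S|\,\Gamma^{1/\delta-1}\big).
\end{equation}

Call the $\beta$-open clusters of short edges \emph{cells}. We grow a union $S$ of cells, beginning with the cell of the starting point, and \emph{serve} its vertices one at a time. To serve $v$, reveal the $\beta$-open long edges from $v$ to $V\setminus S$ and add the cells of their ends. If all vertices of $S$ have been served, we say that the exploration \emph{halts}. We then add the cell at the end of the edge of smallest label leaving $S$, and continue. The sets at which the exploration halts are exactly the sets $I_n$ with $\ell_n>\beta$. The choice made at a halt involves only labels larger than $\beta$, which are independent of the open edges.

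When $v$ is served, the short edges in $V\setminus S$ and the open long edges from $v$ to $V\setminus S$ have not been examined. Let $\xi$ be the number of vertices added. Considering only the cases in which exactly one open long edge is found, we get from (\ref{mu}) and (\ref{depl})
\[
1-E[e^{-h\xi}\mid\text{past}]\ge e^{-\beta\Gamma}\beta\sum_zJ'(v,z)\mu^S(z)\ge(1+c_1/2)h,
\]
provided that $i$ is large and $|S|\le c\,\Gamma_i^{1-1/\delta}$ with $c$ small. Let $S_n$ be the set just after the $n$th service. Then
\[
\exp\big(h[(1+c_1/2)n-|S_n|]\big),
\]
stopped when the size bound is violated, is a supermartingale starting below $1$. At a halt $|S_n|=n$, so for $n\ge As_i$ its value is at least $e^{c_1A/2}$. The maximal inequality finishes the proof.
\end{proof}

\subsection{Labels for $\delta<1/3$}

\begin{corollary}\label{C.high}
If $\delta<1/3$, then almost surely
\[
\sup_{n\ge1}\ \frac{(\ell_n-\beta_c)\sqrt n}{\log(n+10)}<\infty .
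\]
\end{corollary}

\begin{proof}
Here $\theta_i=\Gamma_i$. By (\ref{mf}), Lemma \ref{L.drift} applies with $\beta=\beta_c+C\Gamma_i$. Take $A=i^2$. Since $1/\delta-1>2$, the range of the lemma contains $[i^2s_i,(i+1)^2s_{i+1}]$ for large $i$. For $n$ in this interval, $\Gamma_i\le Cn^{-1/2}\log n$. Apply the Borel--Cantelli lemma.
\end{proof}

\subsection{Labels for $\delta\ge1/3$}

\begin{lemma}\label{L.env}
Let $1/3\le\delta<1$ and $\eta>0$. There is $m$ such that the following holds for all large $k$, with $n_k=\lfloor s_{k-m}\rfloor$. There is a deterministic non-increasing function $b$ on $\{1,\dots,n_k\}$ such that
\begin{equation}\label{haz}
\Gamma_k\sum_{n\le n_k}b(n)\,\theta(b(n))\le\eta ,
\end{equation}
and such that, with probability at least $1-\eta$, the $k$-invasion satisfies $\ell_n\le b(n)$ for all $n\le n_k$.
\end{lemma}

\begin{proof}
Let $i_0=\lceil C_3\log k\rceil$, with $C_3$ a large constant. We choose increasing sizes $r_i$ and non-increasing levels $\beta_i$, and put $b(n)=\beta_i$ for $r_i\le n<r_{i+1}$, $i_0\le i\le k-m$. The level $\beta_i$ is the least solution of an equation $\theta(\beta_i)=\vartheta_i$. The numbers $\vartheta_i$ below decrease in $i$, and the choice of $C_3$ ensures that $\vartheta_{i_0}\to0$ as $k\to\infty$. So $\beta_i\le\beta_c+1$ for large $k$.

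\emph{Case $\delta=1/3$.} Let $A_i=\min(i^{1/4},k-i)$, $r_i=A_is_i$ and $\vartheta_i=2\theta_i/\beta_c$. We have $\Gamma_i^{1-1/\delta}\asymp\sqrt i\,s_i$, so the range of Lemma \ref{L.drift} contains $[r_i,r_{i+1})$. The probability that $\ell_n>\beta_i$ for some $n$ in this interval is at most $e^{-cA_i}$.

\emph{Case $\delta>1/3$.} Let $L_i=(1+\log N)(k-i)$, $r_i=s_i$ and $\vartheta_i=L_i^{C_1}\theta_i$. By Lemma \ref{L.big}, except with probability $N^{k-i}e^{-L_i}=e^{-(k-i)}$, every $i$-ball in the $k$-ball contains a $\beta_i$-open $i$-cluster of size at least $L_is_i$. Condition on layers $1,\dots,i$, choose one such cluster in each $i$-ball, and call it \emph{big}. For large $m$ we have $L_is_i>s_{i+1}$.

Suppose that $\ell_n>\beta_i$ for some $n\in[r_i,r_{i+1})$. Then $I_n$ contains no vertex of a big cluster, and no vertex of $I_n$ has a $\beta_i$-open edge of layer $i+1$ to the big cluster of its own $i$-ball. As long as no big cluster has been reached, these edges are unexamined at the moment when the vertex is invaded. Hence the conditional probability of this event is at most $\exp(-\beta_ct_{i+1}L_is_i\cdot s_i)\le e^{-c(k-i)}$.

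In both cases the sum of the failure probabilities over $i$ is at most $\eta/2$ when $m$ and $k$ are large.

It remains to treat the sizes $n<r_{i_0}$, where $r_{i_0}\le k^C$. Let $j$ be the least integer with $N^j>r_{i_0}$. For a large constant $C_4$, with probability tending to $1$, all pairs in the $j$-ball of the starting point are joined by edges of layer $j$ with labels at most $k^{C_4}$. On this event $\ell_n\le k^{C_4}$ for $n<r_{i_0}$, and we put $b(n)=k^{C_4}$ there.

Since $\Gamma_is_i\theta_i=1$, the left side of (\ref{haz}) is at most
\[
\Gamma_kk^C+C\sum_{i\le k-m}(k-i)^C\,\Gamma_k/\Gamma_i\le Ck^CN^{-\delta k}+C\sum_{j\ge m}j^CN^{-\delta j},
\]
which is at most $\eta$ for large $m$ and $k$.
\end{proof}

\section{The trees of the minimal spanning forest}

\subsection{Invasions and trees}

We recall the relation between the two objects (see \cite{LPS}). The edge of smallest label leaving a finite set belongs to $\cF$. Hence $I(x)$ lies in the tree of $x$, and two vertices whose invasions meet lie in the same tree.

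Suppose that $\delta<1$, so that all $\beta_c$-open clusters are finite. We call them \emph{critical clusters}. Then $\ell_n>\beta_c$ for infinitely many $n$, and therefore $I(x)$ is a union of critical clusters.

\begin{lemma}\label{L.disj}
Let $\delta<1/3$. Almost surely, if $I(x)$ and $I(y)$ are disjoint, then $x$ and $y$ lie in different trees.
\end{lemma}

\begin{proof}
By Corollary \ref{C.high}, $\limsup\ell_n\le\beta_c$ for both invasions. So the edges of each invasion form an infinite locally finite tree, which contains a ray. If $x$ and $y$ were in the same tree of $\cF$, these two disjoint rays would give a doubly infinite path in $\cF$. Some label on it exceeds $\beta_c$, and the upper limit of the labels in each direction is at most $\beta_c$. Hence the path has an edge of largest label. Both ends of this edge lie in infinite clusters of smaller labels, contrary to the definition of $\cF$.
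\end{proof}

\subsection{One tree for $\delta\ge1/3$}

The idea is that the beginning of the $k$-invasion is part of the true invasion, although it does not depend on layer $k+1$. That layer can then be used to join two invasions.

Let $u_1=x,u_2,\dots$ be the vertices of the $k$-invasion in order, let $S_r=\{u_1,\dots,u_r\}$, and let $\ell_r^k$ be its labels. Given a non-increasing function $b$, we say that there is an \emph{escape} from $u_r$ if some infinite path starts at $u_r$ with an edge of layer greater than $k$, never returns to $S_r$, and has all its labels at most $b(r)$. The sequence $u_1,\dots,u_r$ is determined by edges of layers at most $k$ that touch $S_r$. Conditioning on it gives
\begin{equation}\label{esc}
P(\text{escape from }u_r)\le\Gamma_k\,b(r)\,\theta(b(r)).
\end{equation}

\begin{lemma}\label{L.cont}
If $\ell^k_r\le b(r)$ and there is no escape from $u_r$ for every $r\le n$, then $S_n\subset I(x)$.
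\end{lemma}

\begin{proof}
Suppose that $S_n\not\subset I(x)$. For each edge $f$ used by the true invasion, let $r(f)<n$ be the largest $r$ such that all of $S_r$ had been invaded before $f$ was used. At that moment the edge from $S_{r(f)}$ to $u_{r(f)+1}$ chosen by the $k$-invasion was available. So the label of $f$ is at most $\ell^k_{r(f)}\le b(r(f))$.

In particular the labels are bounded, and the invasion tree contains a ray from $x$. Along this ray $r(f)$ is non-decreasing. Let $f$ be the last edge of the ray whose initial vertex lies in $S_{r(f)}$. It exists because the first edge has this property and $S_n$ is finite. Denote its initial vertex by $u_r$, so that $r\le r(f)$. All later vertices of the ray avoid $S_{r(f)}$, and the labels of $f$ and of all later edges are at most $b(r(f))\le b(r)$.

If $f$ had layer at most $k$, it would be the edge chosen by the $k$-invasion at step $r(f)$, and it would end at $u_{r(f)+1}$. The next edge $f'$ of the ray would then start in $S_{r(f')}$, contrary to the choice of $f$. So $f$ has layer greater than $k$, and there is an escape from $u_r$.
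\end{proof}

\begin{theorem}\label{T.one}
On $\Omega_N$ with $\delta\ge1/3$, almost surely any two invasions meet, and $\cF$ is connected.
\end{theorem}

\begin{proof}
If $\delta\ge1$, then for every $\beta$ the $\beta$-open cluster of $x$ is finite, so it is contained in $I(x)$. Hence $I(x)=\Omega_N$.

Let $1/3\le\delta<1$ and fix $x,y$. Given $\eta>0$, take $m$, $n_k$ and $b$ from Lemma \ref{L.env}. For large $k$, let $S^x_k$ and $S^y_k$ be the sets of the first $n_k$ vertices of the $k$-invasions from $x$ and $y$. They lie in one $k$-ball and depend only on layers $1,\dots,k$. Consider the $\beta_c$-open edges of layer $k+1$ attached to ordered pairs in $S^x_k\times S^y_k$, and call them \emph{links}. Given layers $1,\dots,k$, the number of links is Poisson with the deterministic mean
\[
\lambda_k=\tfrac12\beta_c\,t_{k+1}n_k^2 .
\]
Up to constants depending on $m$, $\lambda_k$ is of order $1$ if $\delta>1/3$ and of order $1/k$ if $\delta=1/3$. Let $G_k$ be the event that there is exactly one link. It is independent of layers $1,\dots,k$ and determined by layers $1,\dots,k+1$. So the events $G_k$ are independent, and
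\begin{equation}\label{div}
\sum_kP(G_k)=\sum_k\lambda_ke^{-\lambda_k}=\infty .
\end{equation}

Denote by $I^-$ the invasions in the configuration from which the links at scale $k$ have been deleted. Let $F_k$ be the event that $S^x_k\not\subset I^-(x)$ or $S^y_k\not\subset I^-(y)$. It is independent of $G_k$. Deleting the links does not change the $k$-invasions and creates no escapes. So Lemmas \ref{L.env} and \ref{L.cont}, together with (\ref{esc}), give $P(F_k)\le4\eta$.

Suppose that $G_k$ occurs and $F_k$ does not, and let $(u,v)$ be the link. The invasion from $x$ is the same with and without the link until it first contains $u$ or $v$. This does happen, because $u\in I^-(x)$. So $I(x)$ contains the critical cluster of $u$ and $v$. The same is true of $I(y)$, and the invasions meet.

Given $W>0$, use (\ref{div}) to choose a finite set of large indices $k$ over which $\sum P(G_k)\in[W,W+1]$. Then
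\[
P(I(x)\cap I(y)=\emptyset)\le\prod_k(1-P(G_k))+\sum_kP(G_k\cap F_k)\le e^{-W}+4\eta(W+1).
\]
Let $\eta\to0$ and then $W\to\infty$.
\end{proof}

\subsection{Infinitely many trees for $\delta<1/3$}

\begin{theorem}\label{T.many}
Consider $\Omega_N$ with $0<\delta<1/3$, or $\Z^d$ with $0<\alpha<\min(1,d/3)$. The probability that $x$ and $y$ lie in the same tree tends to $0$ as their distance tends to infinity, and $\cF$ has infinitely many trees almost surely.
\end{theorem}

\begin{proof}
The first assertion implies the second, since for every $r$ we can then choose $r$ points that lie in distinct trees with probability as close to $1$ as we wish. By Lemma \ref{L.disj} it suffices to show that $P(I(x)\cap I(y)\ne\emptyset)\to0$.

Take $q$ from (\ref{tri}) and put $\zeta=1/(4q)$. Let
\[
\varepsilon(n)=D_1n^{-1/2}\log(n+10),
\]
which is decreasing for $n\ge1$. The constant $D_1$, and a second constant $D_2$, will be chosen in Step 1. From then on $C$ may depend on them. The letters $r,r_1,r_2,n_0$ denote powers of $2$, as does $n$ from Step 2 on.

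\emph{Step 1. Regular invasions.} We build an invasion one critical cluster at a time. Let $C_0$ be the critical cluster of the starting point. Given $C_0,\dots,C_j$, let $v_j$ be the size of their union, and let $C_{j+1}$ be the critical cluster at the end of the edge of smallest label leaving the union. We call this edge the \emph{entrance} of $C_{j+1}$, and $v_j$ the \emph{date} of $C_{j+1}$. The date of $C_0$ is $0$.

We shall use the following observation repeatedly. Just after $C_j$ has been revealed, nothing is known about the edges outside the union. The edges from $C_j$ to the complement of the union are known only to have labels larger than $\beta_c$.

Say that $C_0$ is \emph{regular} if $|C_0|\le D_2$. Say that $C_{j+1}$ is regular if its entrance has label at most $\beta_c+\varepsilon(v_j)$ and $|C_{j+1}|\le D_2v_j^{1+\zeta}$. Fix $\eta>0$. By Corollary \ref{C.high} we can choose $D_1$ so that all the conditions on labels hold with probability at least $1-\eta$.

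A cluster with date in $[r,2r)$ is entered from one of the fewer than $2r$ vertices that precede it. By the observation above and (\ref{mf}), the probability that some such cluster satisfies the condition on its label and has more than $r^{1+\zeta}$ vertices is at most
\[
2r\,|J|\,\varepsilon(r)\,P_{\beta_c}(|\cC|\ge r^{1+\zeta})\le Cr^{-\zeta/2}\log(r+10).
\]
This is summable over powers of $2$. So we can choose $D_2$ such that all clusters are regular with probability at least $1-2\eta$.

We call a cluster \emph{retained} if it and all earlier ones are regular. Let $T^x(n)$ be the union of the retained clusters with dates less than $n$ in the invasion from $x$. Then $|T^x(n)|\le Cn^{1+\zeta}$.

\emph{Step 2. The late clusters are spread out.} Fix a finite set $S$, and run the invasion from a point outside $S$ in the graph with $S$ deleted. Let $g_r(z)$ be the probability that $z$ lies in a retained cluster with date in $[r,2r)$. Let $g_0(z)$ be the probability that $C_0$ is retained and contains $z$. Put $H_r=g_0+\sum_{1\le r_1\le r}g_{r_1}$. Then
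\[
\|g_0\|_1\le C,\qquad\|H_r\|_1\le Cr^{1+\zeta}.
\]

If $z$ is counted by $g_r$, then the entrance of its cluster starts at a vertex $u$ counted by $H_r$ and has label in $(\beta_c,\beta_c+\varepsilon(r)]$. Its other end is joined to $z$ by a $\beta_c$-open path outside all clusters revealed up to that of $u$. Let $\pi=J*\tau$, with $J(0,0)=0$. Conditioning at the time when the cluster of $u$ is revealed, we get
\begin{equation}\label{peel}
g_r\le\varepsilon(r)\,\pi*H_r .
\end{equation}
By (\ref{tri}) and $\tau(0)=1$, the functions $\pi$, $\pi*\pi$ and $\pi*\pi*\pi$ belong to $\ell^q$. Applying (\ref{peel}) twice gives
\[
\begin{aligned}
\pi*H_n\le{}&\pi*g_0+\sum_{r_1\le n}\varepsilon(r_1)\,\pi*\pi*g_0\\
&+\sum_{r_2\le r_1\le n}\varepsilon(r_1)\varepsilon(r_2)\,\pi*\pi*\pi*H_{r_2}.
\end{aligned}
\]
Hence $\|\pi*H_n\|_q\le Cn^\zeta\log^2(n+10)$. One more application of (\ref{peel}) yields, uniformly in $S$,
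\[
\|g_n\|_q\le C\varepsilon(n)\,n^\zeta\log^2(n+10).
\]
If $|S|\le Cn^{1+\zeta}$, then H\"older's inequality gives
\begin{equation}\label{touch}
\varepsilon(n)\sum_zg_n(z)J(z,S)\le\varepsilon(n)\,|J|\,\|g_n\|_q\,|S|^{1-1/q}\le Cn^{-1/(2q)}\log^4(n+10).
\end{equation}

\emph{Step 3. The first contact.} Call two sets \emph{$n$-close} if they intersect or are joined by an edge with label at most $\beta_c+\varepsilon(n)$. Fix $n_0$. The set $T^x(n_0)$ and its neighbours along such edges form a finite set, whose law is translation-covariant. So the probability that $T^x(n_0)$ and $T^y(n_0)$ are $n_0$-close tends to $0$ as the distance between $x$ and $y$ grows.

Suppose that these two sets are not $n_0$-close, that both invasions have only regular clusters, and that the invasions meet. Then for some $n\ge n_0$ the sets $T^x(n)$ and $T^y(n)$ are not $n$-close, while $T^x(2n)$ and $T^y(2n)$ are $2n$-close and hence $n$-close. One of the following must occur:
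\begin{itemize}
\item $S=T^x(n)$ is $n$-close to $T^y(2n)$ but not to $T^y(n)$;
\item $S=T^y(2n)$ is $n$-close to $T^x(2n)$ but not to $T^x(n)$.
\end{itemize}
We treat the first case, the second being the same.

Let $C_*$ be the first cluster of the invasion from $y$ that is $n$-close to $S$. Its date is in $[n,2n)$. If it met $S$, it would be contained in $S$, and its entrance, whose label is at most $\beta_c+\varepsilon(n)$, would make an earlier cluster $n$-close to $S$. So up to and including $C_*$, the invasion from $y$ agrees with the invasion in the graph with $S$ deleted. Moreover $C_*$ is joined to $S$ by an edge with label in $(\beta_c,\beta_c+\varepsilon(n)]$.

Now condition on the exploration that produced $S$, on the event that its clusters were regular. This exploration has examined only edges touching $S$. It has shown that the edges leaving $S$ have no labels below certain thresholds, which are at least $\beta_c$, and above these thresholds the Poisson processes are unchanged. So the conditional probability of the event just described is bounded by (\ref{touch}). Altogether, as the distance between $x$ and $y$ tends to infinity,
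\[
\limsup P(I(x)\cap I(y)\ne\emptyset)\le4\eta+C\sum_{n\ge n_0}n^{-1/(2q)}\log^4(n+10),
\]
where the sum is over powers of $2$. Let $n_0\to\infty$ and then $\eta\to0$.
\end{proof}

Theorems \ref{T.one} and \ref{T.many} together give the main result.

\begin{theorem}\label{T.main}
For every $N\ge2$, the minimal spanning forest on $\Omega_N$ is almost surely a single tree if $\delta\ge1/3$, and it almost surely has infinitely many trees if $0<\delta<1/3$.
\end{theorem}

\section{Further questions}

We expect that the forest on $\Z^d$ is connected for $d/3\le\alpha<1$. Our proof of connectivity uses the independence of the layers and of disjoint balls, and a substitute for this would be needed.

For nearest neighbour percolation, the proof of Theorem \ref{T.many} uses only (\ref{tri}), (\ref{mf}) and the conclusion of Corollary \ref{C.high}. Our proof of that corollary relies on long edges. Is there a comparably direct proof for the nearest neighbour lattice in high dimensions?

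We have treated constant $c_k$. Is the forest connected for the connection probabilities of \cite{DG2}, with $\delta=1$ and $c_k$ of logarithmic or polynomial growth?

The proof of Theorem \ref{T.one} suggests that at $\delta=1/3$ two invasions can remain apart for very many scales. What is the law of the scale at which they meet, and how does the simple random walk on the resulting tree behave?

\end{document}
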